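\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\partial}
\def\eps{\epsilon}
\def\LL{\mathcal L}
\def\TT{\mathcal T}
\def\ZZ{\mathcal Z}
\def\EE{\mathcal E}
\def\HH{\mathcal H}
\def\NN{\mathcal N}
\def\cf{\mathfrak a}
\def\lo{\mathrm{lo}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Euler-Korteweg System in the Energy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler-Korteweg system on the line, for arbitrary capillarity and pressure laws. The Cauchy theory of Benzoni-Gavage, Danchin and Descombes requires a velocity in $H^s$ with $s>3/2$. We prove well-posedness for all data without vacuum in the energy space, which corresponds to $s=0$. Below an explicit energy threshold the solutions are global. The proof combines a change of coordinates, a gauge transform, a paradifferential normal form, and Strichartz and bilinear estimates on a transported background.
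\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the one-dimensional Euler-Korteweg system
\begin{equation}\label{EK}
\begin{aligned}
\rho_t+(\rho v)_x&=0,\\
(\rho v)_t+(\rho v^2+p(\rho))_x&=\D_x\Big(\D_x(\rho K\rho_x)-\tfrac12(\rho K'+3K)\rho_x^2\Big),
\end{aligned}
\end{equation}
for the density $\rho>0$ and velocity $v$ of an inviscid capillary fluid on $\R$. The capillarity $K=K(\rho)>0$ and the pressure $p$ are smooth functions on $(0,\infty)$, and $(\rho,v)$ tends to a constant state $(\bar\rho,0)$ at infinity. The system includes
\begin{itemize}
\item the Madelung form of nonlinear Schr\"odinger equations, when $K=1/\rho$,
\item Boussinesq equations in mass coordinates, when $K=\rho^{-5}$, and
\item the classical van der Waals-Korteweg model, when $K$ is constant.
\end{itemize}
The first two cases are semilinear in suitable variables. In general \eqref{EK} is a quasilinear Schr\"odinger flow with quadratic interactions.

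The conserved Hamiltonian is
\[
H=\int\tfrac12\rho v^2+\tfrac12K(\rho)\rho_x^2+\Pi(\rho)\,dx,\qquad \Pi''=p'/\rho,\quad \Pi(\bar\rho)=\Pi'(\bar\rho)=0,
\]
and the associated energy space is
\[
\EE=\{(\rho,v):\ \rho-\bar\rho\in H^1,\ v\in L^2,\ \inf\rho>0\}.
\]
The scaling $(\rho,v)\mapsto(\rho,\nu v)(\nu^2t,\nu x)$ replaces $p$ by $\nu^2p$ and preserves the $\dot H^{1/2}\times\dot H^{-1/2}$ norm. Thus $\EE$ lies half a derivative above scaling.

For general $K$, Benzoni-Gavage, Danchin and Descombes \cite{BDD1,BDD2} proved local well-posedness in $H^{s+1}\times H^s$ for $s>3/2$. Global solutions for small irrotational data in dimensions $d\ge3$ were found by Audiard and Haspot \cite{AH}; see \cite{KTY} for recent lifespan bounds in dimensions $d\geq2$. In one dimension, global well-posedness is listed as open in \cite{Aud}, even near a constant state. The stability theory of solitary waves \cite{BDDJ} measures distances in $\EE$, but it applies only to more regular solutions, and only for as long as they exist.

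At the level of the energy, the case $K=1/\rho$ can be treated through the Schr\"odinger equation. This gives the weak solutions of Antonelli and Marcati \cite{AM}, and Wegner's well-posedness theorem \cite{Weg} for the hydrodynamic Gross-Pitaevskii equations. For other capillarities, finite energy solutions have been constructed after adding viscosity \cite{GL}, or after relaxing the notion of solution \cite{ELS}. The general theory of quasilinear Schr\"odinger equations with quadratic interactions \cite{MMT} needs more regularity, as well as spatial summability. The lower thresholds of Ifrim and Tataru \cite{IT3} concern cubic interactions.

Our main result is that \eqref{EK} is well-posed in $\EE$. We call data or solutions \emph{smooth} if $(\rho-\bar\rho,v)$ belongs to $H^\infty$, respectively to $C_tH^\infty$.

\begin{theorem}\label{t:lwp}
For each $C_0>1$ there is $T>0$ with the following property. Smooth data in
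\[
\EE(C_0)=\{(\rho,v)\in\EE:\ \inf\rho>C_0^{-1},\ \sup\rho<C_0,\ \|(\rho_x,v)\|_{L^2}<C_0\}
\]
generate smooth solutions on $[-T,T]$, and the solution map has a unique continuous extension $\EE(C_0)\to C([-T,T];\EE)$. The resulting solutions satisfy \eqref{EK} in the sense of distributions and conserve $H$. They can be continued for as long as $\rho$ takes values in a compact subset of $(0,\infty)$.
\end{theorem}

\begin{theorem}\label{t:gwp}
Let $0\le\rho_-<\bar\rho<\rho_+\le\infty$, and assume that $\Pi\ge0$ on $(\rho_-,\rho_+)$. Then \eqref{EK} is globally well-posed for data in $\EE$ such that $\rho_0$ takes values in $(\rho_-,\rho_+)$ and
\begin{equation}\label{threshold}
H(\rho_0,v_0)<2\min_\pm\Big|\int_{\bar\rho}^{\rho_\pm}\sqrt{2K\Pi}\,d\rho\Big|.
\end{equation}
\end{theorem}

This covers all small data if $p'(\bar\rho)>0$. It covers all of $\EE$ if $p=\rho^n$ with $n>1$ and $K=\rho^{-j}$ with $2\le j\le n+2$, since both integrals then diverge. Also, a conditional orbital stability estimate for a solitary wave keeps the density in a compact set. By Theorem~\ref{t:lwp}, such an estimate therefore holds for all time and for all small perturbations in $\EE$. Uniqueness is understood in the sense of limits of smooth solutions; we do not address unconditional uniqueness, vacuum, or the periodic problem.

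The proof follows the strategy of Ai and Liu \cite{AL} for the dispersion generalized Benjamin-Ono equation, which builds on \cite{Tao,ITBO}. They divide the nonlinearity into three parts. One is removed by a gauge transform and one by a normal form. The third, for which the gauge would be unbounded, stays in the linear flow as a transport term.

We first straighten the principal part by a change of variable, as in \cite{LP}, and remove the quadratic terms by an exponential conjugation, as in \cite{HO,Tao}. This gives a cubic Schr\"odinger equation with a transport term $B\D_y$, where $B_y$ is quadratic in the solution. Gauging this term away would cost derivatives, so we keep it. Unlike the coefficient in \cite{AL}, $B$ is neither of low frequency nor regular in time, and we do not construct a parametrix. Instead we obtain a lossless $L^4$ Strichartz estimate from the two-particle commutator argument of \cite[Section 3]{AL}, applied at every relative frequency. Related uses of bilinear virial identities appear in \cite{PV,IT3}. A paradifferential normal form removes the one interaction in $B$ that bilinear estimates cannot control.

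The transport also forces us to compare solutions with the loss of a full derivative. At that level, the feedback from high to low frequencies is exactly borderline. We close the estimate by building the normal form and the gauge into the variation itself.

Sections~\ref{s:bil} and \ref{s:str} contain the linear analysis, and Section~\ref{s:nf} the change of variables. The bounds for the full and linearized equations are proved in Sections~\ref{s:full} and \ref{s:lin}, and the two theorems in Section~\ref{s:wp}.

\section{Bilinear estimates}\label{s:bil}

\subsection{Notation and hypotheses}
We work with smooth functions of $(t,y)\in[0,T]\times\R$, where $T\le1$. We write $L^pL^q=L^p_tL^q_y$, $L^p=L^pL^p$, and
\[
S=L^\infty L^2\cap L^4,\qquad S'=L^1L^2+L^{4/3}.
\]
Let $\tau_hf(y)=f(y+h)$. By $L(f_1,\dots,f_n)$ we mean an integral of products $\tau_{h_1}f_1\cdots\tau_{h_n}f_n$ against a complex measure of mass $O(1)$. Any entry may be conjugated.

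For $j\in\mathbb Z$ let $N_j=(1.01)^{|j|}$ and $\xi_j=\operatorname{sgn}(j)N_j$. Take a Littlewood-Paley partition $1=\sum P_j$, with $P_0$ supported in $|\xi|\le2$ and the other $P_j$ in $|\xi-\xi_j|\le N_j/50$. We call these sets \emph{blocks}, and write $f_j=P_jf$. The symbol of $P_{\le N}$ is even, has values in $[0,1]$, equals $1$ for $|\xi|\le N$, and vanishes for $|\xi|\ge2N$. Set
\[
P_j^\lo=P_{\le N_j/1000},\qquad f^{<j}=P_j^\lo f,\qquad f^{>j}=f-f^{<j}.
\]
The relation $N_l\gg N_j$ means $N_l>2000N_j$, and $N_l\lesssim N_j$ in a sum means its negation. A \emph{bump at scale $N$} is a multiplier $\chi(D/N)$, with $\chi$ in a bounded subset of $C_c^\infty$. For $j\ne0$, $P_j^\parallel$ is a bump at scale $N_j$ which equals $1$ for $|\xi-\xi_j|\le N_j/10$ and vanishes for $|\xi-\xi_j|\ge N_j/5$.

In this section and the next we consider
\begin{equation}\label{Ldef}
\LL=\D_t+B\D_y-i\D_y^2,\qquad B=\int_{-\infty}^y\gamma,\qquad\gamma=\im(s\Psi^2),
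\end{equation}
where, for a sufficiently small $\eps$ and all $N\gtrsim1$,
\begin{equation}\label{hyp}
\|\Psi\|_S+\|\LL\Psi\|_{S'}\lesssim\eps,\quad |s|\lesssim1,\quad|s_y|\lesssim|\Psi|,\quad\|\D_tP_{\le N}s\|_{L^4+L^2L^\infty}\lesssim\eps N.
\end{equation}
In particular $\|B\|_{L^\infty}+\|\gamma\|_{L^2}\lesssim\eps^2$. We measure functions by
\[
[f]^2=\|f\|_{L^\infty L^2}^2+\eps^2\|f\|_{L^4}^2+\sup_h\iint|\LL f|\,|\tau_hf|\,dy\,dt .
\]
If $Q$ is a bump, then $[Q,B]\D_yf=[Q\D_y,B]f-Q(\gamma f)=L(\gamma,f)$. Hence
\begin{equation}\label{bump}
\|\LL Q\Psi\|_{S'}+[Q\Psi]\lesssim\eps,
\end{equation}
uniformly in the scale of $Q$.

\subsection{The commutator argument}

\begin{lemma}\label{l:two}
Let $\lambda\gtrsim1$, and let $b_1(t,y_1)$, $b_2(t,y_2)$ be real with $|b_i|\ll1$. Suppose that $U(t,y_1,y_2)$ has Fourier support in $\{\lambda\le\pm(\xi_1-\xi_2)\lesssim\lambda\}$ for one choice of sign, and that $(\D_t+b_1\D_1+b_2\D_2-i\Delta)U=F$. Then
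\[
\lambda\sup_h\|U(t,y,y+h)\|_{L^2}^2\lesssim\|U\|^2_{L^\infty L^2}+\iiint|F||U|+(|\D_1b_1|+|\D_2b_2|)|U|^2 .
\]
\end{lemma}

\begin{proof}
Take the sign $+$. Let $\varphi_0$ be a real Schwartz function with $\varphi_0(0)\neq0$ and Fourier support in $[-\frac1{10},\frac1{10}]$. With $z=y_1-y_2$, put $\varphi=\lambda^{1/2}\varphi_0(\lambda(z-h))$ and $\chi=\int_{-\infty}^z\varphi^2$, so that $\chi$ is bounded. Then
\begin{align*}
\frac d{dt}\iint\chi|U|^2={}&\iint2\im\big(\overline{\varphi U}(\D_1-\D_2)(\varphi U)\big)+(b_1-b_2)|\varphi U|^2\\
&+\iint\chi\big((\D_1b_1+\D_2b_2)|U|^2+2\re(F\bar U)\big).
\end{align*}
On the Fourier support of $\varphi U$ we have $\xi_1-\xi_2\ge4\lambda/5$. So the first line is at least $\lambda\iint|\varphi U|^2$. Integration in time bounds $\lambda\iiint|\varphi U|^2$ as required, uniformly in $h$. For fixed $y_1+y_2$, the function $U$ has frequency $O(\lambda)$ in $z$. Its square at any $z$ is therefore bounded by a rapidly decaying average of $|U|^2$ at scale $\lambda^{-1}$, which gives the trace estimate.
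\end{proof}

\begin{proposition}\label{p:bil}
a) Suppose that $\lambda\gtrsim1$, and that $\lambda\le\pm(\xi_1-\xi_2)\lesssim\lambda$ for $\xi_1\in\operatorname{supp}\hat f$ and $\xi_2\in\operatorname{supp}\hat g$. Then
\[
\sup_h\|f\,\tau_hg\|_{L^2}\lesssim\lambda^{-1/2}[f][g].
\]

b) Let $f$ have frequency in block $j\ne0$. Let $\Psi'$ be $(1-P_j^\parallel)\Psi$, or $P_{\le N_j/10}\Psi$, or their difference. Then
\[
\sup_h\|\Psi'\tau_hf\|_{L^2}\lesssim\eps N_j^{-1/2}[f].
\]
\end{proposition}

\begin{proof}
For a), apply Lemma~\ref{l:two} to $U=f\otimes g$, using $\iint|\gamma||f|^2\lesssim\eps^2\|f\|_{L^4}^2$. For b), write $\Psi'$ as a sum of two bumps at scale $N_j$, one on each side of block $j$, and of dyadic pieces at frequencies $\pm2^nN_j$, $n\ge3$. Apply a) and \eqref{bump} to each piece and sum.
\end{proof}

\section{Strichartz estimates with transport}\label{s:str}

\begin{theorem}\label{t:str}
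Assume \eqref{Ldef} and \eqref{hyp}. If $f$ has frequency in a single block, then
\begin{equation}\label{block}
\|f\|_{L^4}^2\lesssim[f]^2\lesssim\|f(0)\|_{L^2}^2+\sup_h\iint|\LL f||\tau_hf|.
\end{equation}
For general $f$ we have
\begin{equation}\label{strich}
\|f\|_S\lesssim\Big(\sum_j[f_j]^2\Big)^{1/2}\lesssim\|f(0)\|_{L^2}+\|\LL f\|_{S'}.
\end{equation}
\end{theorem}

\subsection{The oscillatory part of the transport}
Waves at frequencies near $\xi_j$ and $-\xi_j$ contribute to the low frequencies of $B$. One of them travels together with a solution in block $j$, so the bilinear estimates do not suffice. However, this contribution oscillates rapidly in time.

For $j\neq0$, let $Q_j$ be a bump which equals $1$ for $|\xi+\xi_j|\le N_j/4$ and vanishes for $|\xi+\xi_j|\ge N_j/2$. Let $\mathcal B_j=N_j^{-2}L$ be a bilinear multiplier with symbol $i(\xi_1^2+\xi_2^2)^{-1}$ for $N_j/2\le|\xi_1|,|\xi_2|\le2N_j$. Define
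\begin{equation}\label{nj}
n_j(g)=P_j^\lo\big(s^{<j}\mathcal B_j(Q_j\Psi,g)\big),\qquad\text{so that}\quad\D_y^kn_j(g)=N_j^{k-2}L(s,Q_j\Psi,g).
\end{equation}

\begin{lemma}\label{l:nf}
Let $g$ have frequency in $|\xi-\xi_j|\le N_j/5$, and put $\eps_j=\|Q_j\Psi\|_S+N_j\|s^{>j}\|_{L^4}\lesssim\eps$. Then
\[
P_j^\lo(s\Psi g)=\D_tn_j(g)+e_j+e_j',
\]
where $e_j'$ has frequency $O(N_j)$ and
\begin{align*}
\|e_j\|_{L^1\cap L^{4/3}}&\lesssim\eps\,\eps_jN_j^{-1}\|g\|_S,\\
\|e_j'\|_{L^1}&\lesssim N_j^{-2}\Big(\eps\|g\|_S+\sup_h\iint|\LL g||\tau_hQ_j\Psi|\Big).
\end{align*}
\end{lemma}

\begin{proof}
Put $f=Q_j\Psi$. By frequency support, $P_j^\lo(s\Psi g)=P_j^\lo(s^{>j}\Psi g+s^{<j}fg)$. Moreover,
\[
\D_t\mathcal B_j(f,g)=fg+\mathcal B_j(\LL f-Bf_y,g)+\mathcal B_j(f,\LL g-Bg_y).
\]
So the identity holds with
\begin{align*}
e_j&=P_j^\lo\Big(s^{>j}\Psi g-(\D_ts^{<j})\mathcal B_j(f,g)+s^{<j}\big(\mathcal B_j(Bf_y,g)+\mathcal B_j(f,Bg_y)\big)\Big),\\
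e_j'&=-P_j^\lo\Big(s^{<j}\big(\mathcal B_j(\LL f,g)+\mathcal B_j(f,\LL g)\big)\Big).
\end{align*}
By H\"older's inequality, $S\cdot S\subset L^1\cap L^{4/3}$ and $(L^4+L^2L^\infty)\cdot S\cdot S\subset L^1\cap L^{4/3}$. The bounds now follow from \eqref{hyp} and \eqref{bump}.
\end{proof}

\subsection{The estimate in one block}
The $L^2$ energy identity gives
\[
\|f\|_{L^\infty L^2}^2\lesssim\|f(0)\|_{L^2}^2+\iint|\LL f||f|+\eps^2\|f\|_{L^4}^2.
\]
So the second inequality in \eqref{block} follows from the first, by absorbing $\eps^2\|f\|^2_{L^4}$. For $j=0$ the first is Bernstein's inequality. Let $f$ be in block $j\neq0$, and write $N=N_j$.

\emph{Step 1: removing the oscillation.} Set $\Psi^\parallel=P_j^\parallel\Psi$ and $\Psi^\perp=\Psi-\Psi^\parallel$, so that $\Psi^2=(\Psi^\perp)^2+2\Psi\Psi^\parallel-(\Psi^\parallel)^2$. In $P_j^\lo(s(\Psi^\parallel)^2)$ only $s^{>j}$ contributes, so this term has $L^1$ norm $O(\eps^3/N)$. We apply Lemma~\ref{l:nf} with $g=\Psi^\parallel$ to the middle term and integrate from $-\infty$. This gives
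\[
B^{<j}=B^\perp+\beta_t+B'',\qquad\|B''\|_{L^1L^\infty}\lesssim\eps^2N^{-1},
\]
where
\[
B^\perp_y=\im P_j^\lo\big(s(\Psi^\perp)^2\big),\qquad\beta_y=m:=2\im n_j(\Psi^\parallel).
\]
We have $\|B^\perp\|_{L^\infty}+\|B^\perp_y\|_{L^2}\lesssim\eps^2$, and by \eqref{nj},
\[
\|\beta\|_{L^\infty}+N^{-1}\|m\|_{L^\infty}+\|m\|_{L^2}+N^{-1}\|m_y\|_{L^2}\lesssim\eps^2N^{-2}.
\]
The function $F=(\D_t+B^{<j}\D_y-i\D_y^2)f$ has frequency $O(N)$. It differs from $\LL f$ by $B^{>j}f_y$, whose $L^{4/3}$ norm is $O(\eps^2\|f\|_{L^4})$. The corrected unknown $g=f+\beta f_y$ solves $(\D_t+B^\perp\D_y-i\D_y^2)g=G$, with
\[
G=F+\beta F_y-B''f_y-\beta\D_y(B^{<j}f_y)+B^\perp\D_y(\beta f_y)-2imf_{yy}-im_yf_y.
\]
Here $|\beta F_y|\lesssim L(|F|)$. The next three terms are $O(\eps^2\|f\|_{L^\infty L^2})$ in $L^1L^2$, and the last two are $O(\eps^2\|f\|_{L^4})$ in $L^{4/3}$. Consequently
\begin{equation}\label{gG}
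|g|+N^{-1}|g_y|\lesssim L(|f|),\qquad\sup_h\iint|G||\tau_hg|\lesssim[f]^2,\qquad\|f\|_{L^4}\lesssim\|g\|_{L^4}.
\end{equation}

\emph{Step 2: decomposition in the relative frequency.} Split $g\otimes g$ into a piece with $|\xi_1-\xi_2|\lesssim1$ and dyadic pieces $U_\lambda$ with $\pm(\xi_1-\xi_2)\approx\lambda\ge1$. By Bernstein's inequality, the trace of the first piece on the diagonal has $L^2$ norm $O([f]^2)$. The others have the form
\[
U_\lambda=\int\chi_\lambda(h)g(y_1+h)g(y_2-h)\,dh,\qquad\int(1+\lambda|h|)|\chi_\lambda|\,dh\lesssim1.
\]
They solve the equation of Lemma~\ref{l:two} with $b_i=B^\perp(y_i)$ and with source
\[
F_\lambda=\int\chi_\lambda(h)\Big(G(y_1+h)+\big(B^\perp(y_1)-B^\perp(y_1+h)\big)g_y(y_1+h)\Big)g(y_2-h)\,dh,
\]
plus a symmetric term. The difference of values of $B^\perp$ is bounded by $|h|L(|\Psi^\perp|^2)$. Integrating first in the passive variable, and using \eqref{gG} and Proposition~\ref{p:bil}b), we find
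\[
\iiint|F_\lambda||U_\lambda|\lesssim[f]^2\Big([f]^2+\lambda^{-1}N\sup_h\|\Psi^\perp\tau_hf\|_{L^2}^2\Big)\lesssim[f]^4.
\]
The other terms in Lemma~\ref{l:two} are also $O([f]^4)$. Hence $\|U_\lambda(t,y,y)\|_{L^2}\lesssim\lambda^{-1/2}[f]^2$. Summing in $\lambda$ gives $\|g^2\|_{L^2}\lesssim[f]^2$, which proves \eqref{block}.

\subsection{Summation}
By frequency support,
\begin{equation}\label{comm}
\LL f_j-P_j\LL f=\sum_{N_l\lesssim N_j}[B,P_j]\D_yf_l-\sum_{N_l\gg N_j}P_j(B^{>l}\D_yf_l),
\end{equation}
and the kernel of $P_j$ gives
\begin{equation}\label{comm2}
\|[B,P_j]\D_yf_l\|_{L^{4/3}}\lesssim\eps^2(N_l/N_j)\|f_l\|_{L^4}.
\end{equation}
Let $A^2=\sum[f_j]^2$. By Schur's test, the first sum in \eqref{comm} is $O(\eps^2A)$ in $\ell^2_jL^{4/3}$. Since $\sum_lN_l^2\|B^{>l}\|_{L^2}^2\lesssim\|\gamma\|_{L^2}^2$, we also have $\sum_l\|B^{>l}\D_yf_l\|_{L^{4/3}}\lesssim\eps^2A$. The Littlewood-Paley inequality $\sum\|P_jF\|_{S'}^2\lesssim\|F\|_{S'}^2$ then gives the same bound for the second sum. By \eqref{block},
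\[
A\lesssim\|f(0)\|_{L^2}+\|\LL f\|_{S'}+\eps^2A.
\]
Finally $\|f\|_S\lesssim A$, again by Littlewood-Paley theory. This proves Theorem~\ref{t:str}.

\section{Normal form analysis}\label{s:nf}

\subsection{Flattening the principal part}
Let $(\rho,v)$ be a smooth solution. Put
\[
a=\sqrt{\rho K},\qquad R=\Lambda(\rho):=\int_{\bar\rho}^\rho a,\qquad\mu=\rho^{1/2}a^{1/4}.
\]
We regard functions of $\rho$ as functions of $R$. From now on, primes denote derivatives in $R$. With $D_t=\D_t+v\D_x$ and $Z=\rho^{-1}\D_x$, which commute, \eqref{EK} reads
\[
D_tR=-\mu^4Zv,\qquad D_tv=Z(\mu^4Z^2R-p).
\]
Define
\begin{gather*}
\kappa=\mu'/\mu,\qquad k=\kappa'+2\kappa^2,\qquad\eta=\mu^2v,\\
X=\mu^2Z=a^{1/2}\D_x,\qquad Y=D_t-2\kappa\eta X,\qquad q=XR+i\eta.
\end{gather*}
The complex unknown is a weighted form of the one used in \cite{BDD2}. We have $D_tR=-X\eta+2\kappa\eta XR$ and $[D_t,X]=2\kappa(D_tR)X$. Therefore $YR=-X\eta$, and
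\[
[Y,X]=-\gamma X,\qquad\gamma=-2\kappa D_tR-2X(\kappa\eta)=-k\im(q^2).
\]
Since $\mu^4Z^2R=X^2R-2\kappa(XR)^2$, we also obtain
\[
(Y+\gamma)\eta=X(X^2R-2\kappa|q|^2-p).
\]

Now choose $y(t,x)$ with $Xy=1$ and $y(0,0)=0$. The function $B=Yy$ satisfies $XB=\gamma$. Adding a function of $t$ to $y$, we arrange that $B\to0$ at $-\infty$. In the coordinates $(t,y)$ we have $X=\D_y$ and $Y=\D_t+B\D_y$, and the system becomes
\begin{equation}\label{flat}
YR=-\eta_y,\qquad(Y+\gamma)q=i\D_y(q_y-2\kappa|q|^2-p),\qquad B=\int_{-\infty}^y\gamma.
\end{equation}

\begin{lemma}\label{l:coord}
The map $(\rho_0,v_0)\mapsto(R_0,\eta_0)$ is a homeomorphism from $\EE$ onto the set of pairs in $H^1\times L^2$ whose first component has values in $\Lambda((0,\infty))$. It preserves smoothness and compact support of the perturbation. Consider smooth solutions on $[0,T]$ whose densities lie in a fixed compact subset of $(0,\infty)$. A sequence of these converges in $C_t(H^1\times L^2)$ in the variables $(\rho-\bar\rho,v)(t,x)$ if and only if it does so in the variables $(R,\eta)(t,y)$.
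\end{lemma}

\begin{proof}
The coordinates are related by
\begin{equation}\label{coord}
y_x=a^{-1/2},\quad y_t=B+2\kappa\eta-a^{-1/2}v;\qquad x_y=a^{1/2},\quad x_t=v-a^{1/2}(B+2\kappa\eta).
\end{equation}
Convergence in either set of variables implies uniform convergence of $a$ and $B$. Testing the time derivatives in \eqref{coord} against a bump function in space, we see that the coordinate changes converge locally uniformly. They are also uniformly bi-Lipschitz. If such maps $\phi_n$ converge to $\phi$ and $f_n\to f$ in $L^2$, then $f_n\circ\phi_n\to f\circ\phi$ in $L^2$, as one sees by approximating $f$ by $C_c$ functions. We apply this to the unknowns and the density gradient, along convergent sequences of times. The statement about data is the case $t=0$.
\end{proof}

\subsection{Exponential conjugation}
Let $\zeta=\kappa\bar q$. By \eqref{flat}, and since $iR_y\bar q_y-\eta_y\bar q=\frac i2\D_y|q|^2$,
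\begin{equation}\label{zeta}
(Y+\gamma)\zeta=i\D_y\big(-\kappa\bar q_y+(\tfrac12k+\kappa^2)|q|^2+p_1\big)+i\Omega,
\end{equation}
where $p_1'=\kappa p'$, $p_1(0)=0$, and $\Omega=-\frac12k'R_y|q|^2$. Put $V=\int_{-\infty}^y\Omega$. Since $\D_yY=(Y+\gamma)\D_y$, the imaginary part of \eqref{zeta} is the compatibility condition for
\begin{equation}\label{theta}
\theta_y=\kappa\eta,\qquad Y\theta=\Theta-V,\qquad\Theta:=\kappa R_{yy}-(\tfrac12k+\kappa^2)|q|^2-p_1.
\end{equation}
We solve this with $\theta(0,0)=0$. The function $\vartheta=\log\mu-i\theta$ then satisfies
\[
\vartheta_y=\zeta,\qquad Y\vartheta=-i\kappa\bar q_y+i(\tfrac12k+\kappa^2)|q|^2+ip_1+iV.
\]
Define the conjugated variable
\[
\Psi=e^{-\vartheta}q=\mu^{-1}e^{i\theta}q .
\]
Since $Yq=iq_{yy}-2i(\zeta q)_y-\gamma q-ip'R_y$, we find
\[
\LL\Psi=-(i\zeta_y+i\zeta^2+\gamma+Y\vartheta)\Psi-ip'e^{-\vartheta}R_y.
\]
The terms containing $\bar q_y$ cancel, and we are left with
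\begin{equation}\label{Psi}
\LL\Psi=\NN-iV\Psi,\qquad\NN=-i\big(k|q|^2+\tfrac12kq^2+p_1\big)\Psi-ip'e^{-\vartheta}R_y .
\end{equation}
Also $\gamma=\im(s\Psi^2)$ with $s=-k\mu^2e^{-2i\theta}$, in agreement with \eqref{Ldef}.

\subsection{Bounds on the coefficients}
Fix open intervals $0\in I\Subset I'\Subset\Lambda((0,\infty))$. All implicit constants may depend on these. After scaling, we assume that the pressure is a fixed function multiplied by a number $\nu^2\le\eps$.

A \emph{coefficient} $\cf$ is a finite sum of terms $f(R)e^{in\theta}$, with $n$ and the derivatives of $f$ on $I'$ bounded independently of $\eps$. Its value may change at each occurrence. In schematic formulas we suppress conjugates and finite sums. Thus $q=\cf\Psi$, $\Omega=\cf\Psi^3$, and $\NN=\cf\Psi^3+\eps\cf\Psi$.

\begin{lemma}\label{l:coef}
Suppose that $R$ has values in $I'$ and $\|\Psi\|_S\le\eps$. Then \eqref{hyp} holds, with any coefficient in place of $s$, and
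\[
\|V\|_{L^2L^\infty}\lesssim\eps^3,\qquad\|\LL\Psi\|_{S'}\lesssim\eps\|\Psi\|_S.
\]
\end{lemma}

\begin{proof}
We have $\|\Omega\|_{L^2L^1}\lesssim\|\Psi\|_{L^4}^2\|\Psi\|_{L^\infty L^2}$, which bounds $V$, and then $\LL\Psi$ by \eqref{Psi}. From \eqref{flat} and \eqref{theta},
\[
\cf_y=\cf\Psi,\qquad\cf_t=\D_y(\cf\Psi)+O(|\Psi|^2+|\Psi|+|V|+\eps).
\]
The bound on $\D_tP_{\le N}\cf$ follows, using Bernstein's inequality for $|\Psi|^2\in L^\infty L^1$.
\end{proof}

\section{Estimates for the full equation}\label{s:full}

We use two known facts about regular solutions.
\begin{enumerate}[(F1)]
\item By \cite{BDD2}, for $s>3/2$ the system \eqref{EK} is locally well-posed for $(\rho-\bar\rho,v)\in H^{s+1}\times H^s$ with $\inf\rho>0$, with continuous dependence on the data. The solution persists in this space as long as $\rho$ stays in a compact subset of $(0,\infty)$ and the $H^3\times H^2$ norm stays bounded.
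\item By \cite[Proposition 3.1]{Aud}, for $n\geq1$ the difference of two smooth solutions is bounded in $H^{2n+1}\times H^{2n}$ by a constant times its initial value. The constant depends on the time, on $\inf\rho$, and on the $H^{2n+3}\times H^{2n+2}$ norms of the solutions.
\end{enumerate}
Let $\mathcal D$ be the open convex set of $(R_0,\eta_0)\in H^1\times L^2$ such that $R_0$ has values in $I$ and $\|q_0\|_{L^2}<\eps^2$.

\begin{theorem}\label{t:full}
If $\eps$ is small enough, then smooth data in $\mathcal D$ generate smooth solutions on $[0,1]$. These satisfy $R\in I'$, $\|\Psi\|_S\le\eps$, and
\begin{equation}\label{H1}
\|q\|_{L^\infty H^1}\lesssim\|q_0\|_{H^1}.
\end{equation}
\end{theorem}

\subsection{The bootstrap argument}
Assume that $R\in I'$ and $\|\Psi\|_S\le\eps$ on $[0,T]$, with $T\le1$. Lemma~\ref{l:coef} and \eqref{strich} improve the second bound to $\|\Psi\|_S\lesssim\|\Psi(0)\|_{L^2}\lesssim\eps^2$. Also $\|P_{>1}R\|_{L^\infty}\lesssim\eps$, and $\|\D_tP_{\le1}R\|_{L^\infty}\lesssim\eps$ by \eqref{flat}. So $R$ stays within $O(\eps)$ of $I$. By continuity, both assumptions hold throughout the part of $[0,1]$ on which the solution exists.

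\subsection{Higher regularity}
Differentiating \eqref{Psi} gives
\[
|\LL\Psi_y|\lesssim(|\Psi|^2+|V|+\eps)|\Psi_y|+|\Psi|^4+\eps|\Psi|^2.
\]
Hence $\|\LL\Psi_y\|_{S'}\lesssim\eps(\|\Psi_y\|_S+\|\Psi\|_{L^\infty})$. By \eqref{strich} and Sobolev embedding, $\|\Psi\|_{L^\infty H^1}\lesssim\|\Psi(0)\|_{H^1}$. This is equivalent to \eqref{H1}, since $\|\Psi^2\|_{L^2_y}\lesssim\eps\|\Psi\|_{H^1}$.

Now $\Psi$, $\gamma$ and $V$ are bounded. Differentiating again, and using $\|\Psi_y^2\|_{L^2_y}\lesssim\|\Psi_y\|_{L^2_y}\|\Psi_y\|_{H^1}$, we get $\|\LL\Psi_{yy}\|_{L^2_y}\le C(1+\|\Psi_{yy}\|_{L^2_y})$, where $C$ depends on the data. The energy estimate bounds $\Psi$ in $L^\infty H^2$, and hence $(\rho-\bar\rho,v)$ in $L^\infty(H^3\times H^2)$. By (F1) the solution exists on $[0,1]$, which proves Theorem~\ref{t:full}.

\section{Estimates for the linearized equation}\label{s:lin}

We compare solutions in the flat coordinates, in the space $\HH=L^2\times H^{-1}$.

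\begin{theorem}\label{t:lip}
If $\eps$ is small enough, then any two solutions with smooth data in $\mathcal D$ satisfy
\[
\sup_{t\in[0,1]}\|(R^1-R^0,\eta^1-\eta^0)(t)\|_\HH\lesssim\|(R^1-R^0,\eta^1-\eta^0)(0)\|_\HH .
\]
\end{theorem}

By (F1) and Lemma~\ref{l:coord} we may assume that the data are compactly supported. Join them by a segment in $\mathcal D$, with parameter $\sigma$. By (F1) and (F2), the solutions are Lipschitz in $\sigma$ in every Sobolev norm. By \eqref{coord}, $y(t,x)$ is Lipschitz in $\sigma$ in the uniform norm. So $(R,\eta)(t,y)$ is Lipschitz in $\sigma$ with values in each $H^n([0,1]\times\R)$, and is differentiable for almost every $\sigma$. Fix such a $\sigma$, and denote $\D_\sigma$ at fixed $(t,y)$ by a dot. It suffices to prove
\begin{equation}\label{lingoal}
\|(\dot R,\dot\eta)\|_{L^\infty\HH}\lesssim\|(\dot R,\dot\eta)(0)\|_\HH.
\end{equation}

\subsection{Function spaces}
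By \eqref{strich}, the frequency envelope
\[
c_j=\sum_l\min(N_j/N_l,N_l/N_j)^{1/10}\big(\eps^{-1}[\Psi_l]+\mathbf 1_{l=0}\big)
\]
has $\ell^2$ norm $O(1)$. It is slowly varying, with $[\Psi_j]\le\eps c_j$ and $c_j\ge N_j^{-1/10}$. Every coefficient satisfies
\begin{equation}\label{coefhi}
\|\cf^{>j}\|_{L^4}\lesssim\eps c_jN_j^{-1}.
\end{equation}
Indeed $\cf_y=\cf\Psi$, while $\|P_l(\cf^{<l}\Psi)\|_{L^4}\lesssim\eps c_l$ and $\|\cf^{>l}\Psi\|_{L^4}\lesssim\eps^2N_l^{-1/2}$. In particular $\eps_j\lesssim\eps c_j$ in Lemma~\ref{l:nf}.

We encode the bilinear estimates in the norms
\begin{align*}
\|f\|_\TT&=\|f\|_{L^\infty}+\sup_{l,h}\,(\eps c_l)^{-1}N_l^{1/2}\|\Psi_l\tau_hf\|_{L^2},\\
\|f\|_{S_j}&=\|f\|_S+N_j^{-1/2}\|f\|_\TT+\eps^{-1}N_j^{1/2}\sup_{N_l\le N_j/10}\sup_h\|\Psi_l\tau_hf\|_{L^2}.
\end{align*}
These are translation invariant and monotone in $|f|$. So are their duals $\TT'$ and $S_j'$ for the pairing $\iint|F||f|$. If $f$ has frequency in block $i$, with $N_j/4\le N_i\le4N_j$, then $\|f\|_{S_j}\lesssim[f]$. This follows from Proposition~\ref{p:bil}a), together with \eqref{block} for the terms in $\TT$ with $N_l<10N_i$. Hence $\|Q_j\Psi\|_{S_j}\lesssim\eps$. Moreover, by \eqref{block}, any $f$ in block $j$ satisfies
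\begin{equation}\label{dual}
[f]\lesssim\|f(0)\|_{L^2}+\|\LL f\|_{S_j'}.
\end{equation}

For the unknown $\Phi$ defined below, and for source terms $F$, we set
\[
d_j=N_j^{-1}\big(\|\Phi_j(0)\|_{L^2}+\|\LL\Phi_j\|_{S_j'}\big),\qquad d^2=\sum d_j^2,\qquad\|F\|_\ZZ^2=\sum N_j^{-2}\|F_j\|_{S_j'}^2.
\]
By \eqref{dual}, $[\Phi_j]\lesssim N_jd_j$. A \emph{cubic term} is a sum $G=\sum_lG_l$ with $G_l=L(\cf,\Psi,\Psi,\Phi_l)$, where the measure may depend on $l$.

\begin{lemma}\label{l:Z}
a) We have $\|F\|_\ZZ+\|F_y\|_\ZZ\lesssim\|F\|_{S'}$ and
\[
\|F\|_\ZZ^2\lesssim\sum_jN_j^{-1}\|F_j\|_{\TT'}^2\lesssim\|F\|_{\TT'}^2\le\|F\|_{L^1}^2.
\]

b) We have $\|F\Psi\|_\ZZ\lesssim\eps\sum_jN_j^{1/2}\|F_j\|_{\TT'}$.

c) A cubic term satisfies $\|P_l^\lo G_l\|_{\TT'}\lesssim\eps^2c_ld_l$ for $l\ne0$, and
\[
\|G\|_\ZZ+\|(\D_y^{-1}P_{>1}G)\Psi\|_\ZZ\lesssim\eps^2d.
\]
\end{lemma}

\begin{proof}
Part a) follows from the definitions and the Littlewood-Paley inequality.

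For b), note that $\|\Psi_l\|_{L^\infty}\lesssim\eps c_lN_l^{1/2}$. So the sum of $F_j\Psi_l$ over $N_l\lesssim N_j$ has $\TT'$ norm $O(\eps N_j^{1/2}\|F_j\|_{\TT'})$. For $N_l\gg N_j$, the product has frequency $\approx N_l$ and $\TT'$ norm $O(\eps c_lN_l^{1/2}\|F_j\|_{\TT'})$. In both cases a) applies.

For c), we may assume that $G_l$ is a single product of translates. By \eqref{coefhi}, the contribution of $\cf^{>l}$ has $L^1$ norm $O(\eps^3c_ld_l)$. In the contribution of $\cf^{<l}$, split each $\Psi$ into a low part $P_{\le N_l/10}\Psi$, a parallel part $P_l^\parallel\Psi$, and the rest. If both factors are low, or both are parallel, the product has frequency at least $N_l/2$, whatever the conjugations. It is then annihilated by $P_l^\lo$. In every other term, one factor $\Psi'$ is as in Proposition~\ref{p:bil}b), and the other factor $\Psi''$ has frequency at least $N_l/10$. Therefore, with arbitrary translations,
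\[
\iint|\Psi'\Phi_l|\,|\Psi''f|\lesssim\eps N_l^{1/2}d_l\cdot\eps c_lN_l^{-1/2}\|f\|_\TT .
\]
This proves the first bound.

It follows that $G''=\sum_{l\neq0}P_l^\lo G_l$ satisfies $\|G''\|_{\TT'}\lesssim\eps^2d$. Its two contributions are bounded by a) and b). For $G'=G-G''$ we use $\|G_l\|_{L^{4/3}}\lesssim\eps^2N_ld_l$ to get
\[
\|G_j'\|_{L^{4/3}}\lesssim\eps^2N_j\tilde d_j,\qquad\tilde d_j=\sum_{N_l\lesssim N_j}\frac{N_l}{N_j}d_l,\qquad\|\tilde d\|_{\ell^2}\lesssim d.
\]
This bounds $G'$ in $\ZZ$. Finally,
\[
\big\|P_i\big((\D_y^{-1}P_{>1}G')\Psi\big)\big\|_{L^1}\lesssim\eps^3\sum_{N_j\lesssim N_i}\tilde d_j+\eps^3\sum_{N_j\gg N_i}c_j\tilde d_j\lesssim\eps^3(1+\log N_i)\,d,
\]
which suffices by a).
\end{proof}

\subsection{The combined renormalization}
The variation $\dot\Psi$ needs two corrections. The low frequencies of $\dot\theta$ are not controlled, so we discard them. The velocity $\dot B$ contains the oscillatory interaction of Lemma~\ref{l:nf}, which we absorb into a shift of $y$.

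For a real function $m$, let
\[
\beta=\int_{-\infty}^ym,\qquad\delta=\D_\sigma+\beta\D_y,\qquad r=\delta R,\qquad\omega=P_{\le1}\delta\theta,\qquad\varpi=P_{>1}\delta\theta,
\]
and define
\[
\Phi=\delta\Psi-i\omega\Psi.
\]
Since $[\D_y,\delta]=m\D_y$, we have
\begin{equation}\label{rel}
\begin{gathered}
\delta q=\mu e^{-i\theta}\Phi+(\kappa r-i\varpi)q,\qquad r_y=\re\delta q+mR_y,\\
\omega_y+\varpi_y=\kappa\im\delta q+(\kappa'r+\kappa m)\eta.
\end{gathered}
\end{equation}
We determine $m$ by the equation
\begin{equation}\label{mdef}
m=2\im\sum_{j\ne0}n_j(\Phi_j).
\end{equation}

To solve \eqref{mdef}, fix $t$. Multiplication by a coefficient is bounded on $H^{-1}$, and $L^1\subset H^{-1}$. Also $\|\beta R_y\|_{L^2}+\|\beta q_y\|_{H^{-1}}\lesssim\eps\|m\|_{L^1\cap L^2}$. Hence \eqref{rel} shows that $\|r\|_{L^2}+\|\Phi\|_{H^{-1}}$ and $\|(\dot R,\dot\eta)\|_\HH$ are comparable, up to an error $O(\eps\|m\|_{L^1\cap L^2})$. By \eqref{nj}, the right side of \eqref{mdef} has $L^1\cap L^2$ norm $O(\eps\|\Phi\|_{H^{-1}})$. It is thus an affine contraction in $m$, depending smoothly on $t$. The fixed point is smooth, with integrable derivatives, because $Q_j\Psi$ decays rapidly in $N_j$. For this choice of $m$,
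\begin{equation}\label{equiv}
\|r(t)\|_{L^2}+\|\Phi(t)\|_{H^{-1}}\approx\|(\dot R,\dot\eta)(t)\|_\HH .
\end{equation}

We now derive the equation for $\Phi$. We have $[Y,\delta]=-b\D_y$, where $b=\delta B-Y\beta$ vanishes at $-\infty$ and
\[
b_y=\delta\gamma-Ym.
\]
Commuting $\delta$ through \eqref{Psi} gives
\begin{equation}\label{Phi}
\begin{aligned}
\LL\Phi={}&(\delta\NN-i\omega\NN)-iV\Phi-(2\omega_y\Psi_y+\omega_{yy}\Psi)\\
&-b\Psi_y-i(2m\Psi_{yy}+m_y\Psi_y)-i(\delta V+Y\omega)\Psi .
\end{aligned}
\end{equation}
By \eqref{theta}, $Y\delta\theta=\delta\Theta-\delta V-b\theta_y$. So the low frequencies of $\delta V$ cancel in the last term:
\begin{equation}\label{cancel}
\delta V+Y\omega=\D_y^{-1}P_{>1}(\delta\Omega+m\Omega)+P_{\le1}\big(\delta\Theta-b\theta_y-B\omega_y-B\varpi_y\big)+B\omega_y .
\end{equation}

\subsection{Bounds on the auxiliary variables}
Let $M=d+\|r\|_{L^\infty L^2}$, which is finite by smoothness. The function $W=(1+\D_y)^{-1}\Phi$ satisfies $\|W\|_S\lesssim d$. From \eqref{nj} and \eqref{mdef},
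\begin{equation}\label{mbd}
\|m\|_S+\|m_y\|_{L^1\cap L^2}\lesssim\eps d.
\end{equation}
In \eqref{rel} we write $\cf\Phi=(1+\D_y)(\cf W)-\cf_yW$, and use that $(1+\D_y)^{-1}$ maps $L^1_y$ to $L^2_y\cap L^4_y$. After absorbing a term $\eps\|\varpi\|_{L^\infty L^2}$, we obtain
\begin{equation}\label{aux}
\begin{gathered}
\|\delta q\|_{L^\infty H^{-1}}+\|P_{>1}r\|_{L^\infty L^2}\lesssim d+\eps M,\\
\|r\|_S+\|\varpi\|_S+\|\omega_y\|_{L^\infty H^2}\lesssim M.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:b}
We have $b_y=\D_yb_1+e+e'$, where $\Psi\,\D_yb_1$ is a cubic term and
\[
\|b_1\|_{L^2}+\|e\|_{L^1\cap L^{4/3}}+\sum_jN_j^{1/2}\|P_je'\|_{L^1}\lesssim\eps M.
\]
In particular, $\|b\|_{L^2+L^1L^\infty}\lesssim\eps M$.
\end{lemma}

\begin{proof}
By \eqref{rel}, $\delta\gamma=2\im(s\Psi\Phi)+\cf r\Psi^2+\cf\varpi\Psi^2$. The last two terms belong in $e$, as do $Bm_y$ and the contribution of $\Phi_0$. Set
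\[
b_1=2\im\sum_{j\neq0}\D_y^{-1}(1-P_j^\lo)(s\Psi\Phi_j).
\]
Since $\|s\Psi\Phi_j\|_{L^2}\lesssim\eps N_jd_j$, Schur's test bounds $b_1$. By \eqref{mdef} and Lemma~\ref{l:nf} with $g=\Phi_j$, what remains of $b_y$ is
\[
2\im\sum_{j\neq0}P_j^\lo(s\Psi\Phi_j)-m_t=2\im\sum_{j\neq0}(e_j+e_j').
\]
Here $\|e_j\|_{L^1\cap L^{4/3}}\lesssim\eps^2c_jd_j$, which is summable. Since $\|Q_j\Psi\|_{S_j}\lesssim\eps$, we also have $\|e_j'\|_{L^1}\lesssim\eps N_j^{-1}d_j$. As $e_j'$ has frequency $O(N_j)$, these terms give $e'$. The last claim follows from $b-b_1=\int_{-\infty}^y(e+e')$.
\end{proof}

\subsection{Bounds on the source terms}

\begin{lemma}\label{l:source}
We have $\|\LL\Phi\|_\ZZ\lesssim\eps M$.
\end{lemma}

\begin{proof}
We treat the six terms of \eqref{Phi} in order, using Lemma~\ref{l:Z} throughout.

\emph{1.} Since $\NN$ is $e^{i\theta}$ times a function of $R$ and $q$, the relations \eqref{rel} give
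\[
\delta\NN-i\omega\NN=\cf\Psi^2\Phi+\eps\cf\Phi+(\cf r+\cf\varpi)(\Psi^3+\eps\Psi).
\]
The first term is cubic, and the last is $O(\eps M)$ in $L^1$. For the second, write $\cf\Phi=(1+\D_y)(\cf W)-\cf_yW$, with $\cf W\in L^1L^2$ and $\cf_yW\in L^1$.

\emph{2.} Likewise $V\Phi=(1+\D_y)(VW)-\Omega W$, with $VW\in L^1L^2$ and $\Omega W\in L^1$.

\emph{3.} The third term is $2\D_y(\omega_y\Psi)-\omega_{yy}\Psi$. Both products lie in $L^1L^2$, by \eqref{aux}.

\emph{4.} By Lemma~\ref{l:b},
\[
b\Psi_y=\D_y(b\Psi)-\Psi\D_yb_1-e\Psi-e'\Psi.
\]
Here $b\Psi\in S'$, the second term is cubic, and $e\Psi\in L^1$. Lemma~\ref{l:Z}b) applies to $e'\Psi$.

\emph{5.} Write
\[
2m\Psi_{yy}+m_y\Psi_y=2\D_y(m\Psi_y)-\D_y(m_y\Psi)+m_{yy}\Psi.
\]
The last term is cubic by \eqref{nj}, and $m_y\Psi\in L^{4/3}$ by \eqref{mbd}. We split $m\Psi_y$ into the products $\im n_j(\Phi_j)\,\D_y\Psi_l$. For $N_l\lesssim N_j$ these have $L^{4/3}$ norm $O(\eps^2c_jd_jN_l/N_j)$, which is summable. For $N_l\gg N_j$ the product meets only blocks $i$ with $N_i\approx N_l$. Two bilinear estimates then give, with suitable translations,
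\[
\iint|n_j(\Phi_j)||\D_y\Psi_l||f|\lesssim\frac{N_l}{N_j^2}\sup\|\Phi_j\Psi_l\|_{L^2}\|(Q_j\Psi)f\|_{L^2}\lesssim\eps^2c_lN_j^{-1}d_j\|f\|_{S_i}.
\]
This is square summable in $l$ and summable in $j$. The outer derivative is cancelled by the weight $N_i^{-1}$ in $\ZZ$.

\emph{6.} We use \eqref{cancel}. First,
\[
\delta\Omega+m\Omega=\cf\Psi^2\Phi+(\cf r+\cf\varpi+\cf m)\Psi^3.
\]
Lemma~\ref{l:Z}c) handles the first part. The second part lies in $L^1$, so Lemma~\ref{l:Z}b) handles it.

Next, with $\ell=\log\mu$ we have $\Theta=\ell_{yy}+\cf\Psi^2+\eps\cf$, and so
\[
\delta\Theta=\D_y^2(\kappa r)-2\D_y(m\ell_y)+m_y\ell_y+\cf\Psi\Phi+(\cf r+\cf\varpi)\Psi^2+\eps\cf r .
\]
The product $P_{\le1}(\cf\Psi\Phi)\Psi$ is a cubic term. All other terms in \eqref{cancel} are $O(M)$ in $L^1L^\infty$, by Bernstein's inequality, \eqref{mbd}, \eqref{aux} and Lemma~\ref{l:b}; here we write $B\varpi_y=\D_y(B\varpi)-\gamma\varpi$. After multiplication by $\Psi$ they are $O(\eps M)$ in $L^1L^2$.
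\end{proof}

\subsection{Closing the estimate}
Apply \eqref{comm} to $\Phi$. By \eqref{comm2} and Schur's test, the first sum contributes $O(\eps^2d)$ to $d$. In the second sum, $G_l=B^{>l}\D_y\Phi_l=L(s,\Psi,\Psi,\Phi_l)$ and $P_jG_l=P_jP_l^\lo G_l$. By Lemma~\ref{l:Z}c) this sum is $O(\eps^2d)$ in $\TT'$, uniformly in $j$, so it also contributes $O(\eps^2d)$. Together with Lemma~\ref{l:source} this yields
\[
d\lesssim\|\Phi(0)\|_{H^{-1}}+\eps M .
\]

It remains to bound the low frequencies of $r$. Applying $\delta$ to the first equation of \eqref{flat} gives
\[
r_t=-\D_y(\delta\eta+Br-m\eta)+\gamma r-m_y\eta-bR_y .
\]
By \eqref{mbd}, \eqref{aux}, Lemma~\ref{l:b} and Bernstein's inequality,
\[
\|r\|_{L^\infty L^2}\lesssim\|r(0)\|_{L^2}+d+\eps M.
\]
Combining the two bounds and absorbing $\eps M$, we get $M\lesssim\|r(0)\|_{L^2}+\|\Phi(0)\|_{H^{-1}}$. By \eqref{equiv} this is \eqref{lingoal}, and Theorem~\ref{t:lip} follows.

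\section{Local and global well-posedness}\label{s:wp}

\subsection{Proof of Theorem~\ref{t:lwp}}
By the symmetry $(t,v)\mapsto(-t,-v)$ we may consider positive times. Given $C_0$, choose $I$ to contain $0$ and $\Lambda([C_0^{-1},C_0])$, and then choose $I'$ and $\eps$ as above. Scaling multiplies $\|q_0\|_{L^2}$ by $\nu^{1/2}$ and the pressure by $\nu^2$. So for a small $\nu=\nu(C_0)$, the set $\EE(C_0)$ is carried into $\mathcal D$. We take $T=\nu^2$. Theorem~\ref{t:full} provides the smooth solutions. By Lemma~\ref{l:coord}, it remains to extend the solution map continuously from $\mathcal D$ to $C([0,1];H^1\times L^2)$ in the flat coordinates.

We use the frequency envelope argument of \cite{Tao,ITprimer}. Theorem~\ref{t:lip} extends the solution map to a Lipschitz map from $\mathcal D$, with the metric of $\HH$, into $C_t\HH$. Let $(R^{(n)},q^{(n)})$ be the solution with data $P_{\le2^n}(R_0,\eta_0)$. These data lie in $\mathcal D$ for large $n$, locally uniformly in $(R_0,\eta_0)$. Put
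\[
\alpha_n^2=\int\min\big(2^{-n}\langle\xi\rangle,2^n\langle\xi\rangle^{-1}\big)^2|\hat q_0(\xi)|^2\,d\xi .
\]
Theorem~\ref{t:lip} and \eqref{H1} give
\[
\|q^{(n+1)}-q^{(n)}\|_{L^\infty H^{\pm1}}\lesssim2^{\pm n}\alpha_n .
\]
So the part of this difference at frequency $2^j$ has $L^\infty L^2$ norm $O(2^{-|j-n|}\alpha_n)$. It follows that $q^{(n)}$ converges in $C_tL^2$, and that its limit $q$ satisfies
\[
\|q-q^{(n)}\|_{L^\infty L^2}^2\lesssim\sum_{j\ge n}\alpha_j^2 .
\]
The right side tends to zero uniformly on compact subsets of $\mathcal D$. For fixed $n$, the map from the data to $q^{(n)}\in C_tL^2$ is continuous, by interpolation between Theorem~\ref{t:lip} and \eqref{H1}. Hence $q\in C_tL^2$ depends continuously on the data. Since $R_y=\re q$, this is the required continuity.

The extension is unique because smooth data are dense. Strong convergence in $C_t\EE$ allows us to pass to the limit in \eqref{EK}, in the conservation of $H$, and in the time integral of the identity
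\[
\frac d{dt}\int\rho v^2+K\rho_x^2\,dx=-2\int v\,\D_xp(\rho)\,dx.
\]
While $\rho$ stays in a compact subset of $(0,\infty)$, this identity and Gronwall's inequality bound $\|(\rho_x,v)\|_{L^2}$ on bounded time intervals. The local theory can then be iterated with a uniform time step. The iterates agree on overlaps, as they do for smooth data. This proves the continuation criterion. \qed

\subsection{Proof of Theorem~\ref{t:gwp}}
As long as $\rho$ takes values in $(\rho_-,\rho_+)$, we have for every $x$
\[
H\ge\int\sqrt{2K\Pi}\,|\rho_x|\,dx\ge2\Big|\int_{\bar\rho}^{\rho(t,x)}\sqrt{2K\Pi}\,d\rho\Big|,
\]
because $\rho$ tends to $\bar\rho$ at both ends of the line. By \eqref{threshold} and the conservation of $H$, the density is then confined to a fixed compact subset of $(\rho_-,\rho_+)$. Since $\rho$ is continuous in time with values in $L^\infty$, it never leaves this set. Theorem~\ref{t:lwp} gives global existence, and continuous dependence on every bounded time interval. \qed

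\end{document}
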